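# Ooguri–Vafa integrality for holomorphic discs in compact Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a closed Maslov-zero Lagrangian in a closed symplectic Calabi–Yau threefold, and let $\tau$ be the order of the torsion subgroup of $H_1(L)$. We prove that the genus-zero open Gromov–Witten potential of $L$ is a combination of dilogarithms with coefficients in $\mathbb Z[1/\tau]$. This proves the Ooguri–Vafa integrality conjecture for discs when $H_1(L)$ is torsion-free, and Fukaya's rationality conjecture in general. An example with $L\cong\mathbb{RP}^3$ shows that $\tau$ must be inverted. We also prove that the critical values of the potential have algebraic coefficients, and that at nondegenerate critical points they satisfy the Frobenius congruences predicted by Walcher.

## 1. Introduction

Let $(X,\omega)$ be a closed symplectic six-manifold. Let $L\subset X$ be a closed connected oriented Lagrangian with a spin structure, whose Maslov class vanishes on $H_2(X,L)$. The basic example is a special Lagrangian in a Calabi–Yau threefold. Homology has integer coefficients, and $\tau=|\mathrm{Tors}\,H_1(L)|$.

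Let $J$ be a tame almost complex structure for which no holomorphic sphere meets $L$. Fukaya [F2] defined the genus-zero open Gromov–Witten potential of $(X,L,J)$. Keeping track of homology classes, it is a series
$$W=\sum_{\beta\in H_2(X,L)}N_\beta\,x^\beta,\qquad N_\beta\in\mathbb R .$$
If $b_1(L)=0$, each $N_\beta$ is an invariant of $(X,L,J)$. In general, $W$ is a function of a rank-one local system on $L$. Its critical points are the bounding cochains, and its critical values are the invariants. To fix coordinates we choose an *even framed basis* of $H_1(L)/\mathrm{Tors}$ (§3.3). Such a basis always exists, and it is empty if $b_1(L)=0$.

The *BPS numbers* $n_\beta$ are defined by
$$W=\sum_\beta n_\beta\,\mathrm{Li}_2(x^\beta),\qquad\text{equivalently}\qquad N_\beta=\sum_{k\gamma=\beta}\frac{n_\gamma}{k^2}.\tag{1}$$
Ooguri and Vafa [OV] predicted that they are integers. For rational homology spheres, Fukaya [F2, §8] conjectured that $N_\beta\in\mathbb Q$ and $n_\beta\in\mathbb Z$. Hirschi and Hugtenburg [HH], whose general construction of genus-zero open invariants prompted this paper, also obtain real numbers. They expect these to be rational, or algebraic in the presence of local systems.

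### Previous results

The analogue for closed curves is the Gopakumar–Vafa formula, proved by Ionel and Parker [IP]. For open curves, the following was known.

- **Noncompact targets.** Katz and Liu [KL] computed multiple covers of a disc using a circle action. Yu [Yu] proved all-genus integrality for Aganagic–Vafa outer branes in toric Calabi–Yau threefolds. For the version concerning link invariants, see Liu–Peng–Zhu [LPZ].
- **Compact targets.** Pandharipande, Solomon and Walcher [PSW] computed the disc invariants of the real quintic. Walcher [Wa] found an arithmetic form of integrality on the mirror side. Schwarz, Vologodsky and Walcher [SV, SVW] proved mirror-side integrality theorems by $p$-adic Hodge theory, and [SVW] asks for a symplectic explanation.
- **Rationality.** Haney [Ha] proved rationality under transversality hypotheses. The differently defined counts of Iacovino [Ia] and Ekholm–Shende [ES2] are rational by construction.

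To my knowledge, no integrality theorem was known for general compact pairs $(X,L)$.

### New results

"Generic" refers to the residual set of almost complex structures described in §4.

**Theorem A.** *For generic $J$ and any even framed basis, $n_\beta\in\mathbb Z[1/\tau]$ for all $\beta$. In particular $N_\beta\in\mathbb Q$, and $n_\beta\in\mathbb Z$ if $H_1(L)$ is torsion-free. If $b_1(L)=0$, this holds for every tame $J$ with no sphere meeting $L$.*

The next theorem shows that all denominators come from the linking form of $L$. It uses the twisting operation $T_B$ of §2. It is a genus-zero version, for compact pairs, of the quiver structure proposed in [EKL] for knot conormals.

**Theorem B.** *Let $J$ be generic and $E>0$. There are classes $\beta_1,\dots,\beta_m$, integers $a_i$, and a symmetric matrix $B$ with $B_{ij}\in\frac1\tau\mathbb Z$ and $B_{ii}\in2\mathbb Z[1/\tau]$, such that up to area $E$*
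$$W=T_B\Big(\sum_i a_i\,\mathrm{Li}_2(x_i)\Big)\Big|_{x_i=x^{\beta_i}} .$$

**Theorem C.** *There is a closed example with $L\cong\mathbb{RP}^3$ and some $n_\beta\in\frac14+\frac12\mathbb Z$.*

Thus Fukaya's integrality conjecture is true for integral homology spheres, false for rational homology spheres in general, and true after inverting $|H_1(L)|$.

Let $\Lambda_0$ be the Novikov ring over $\mathbb C$ in a variable $q$. For a homomorphism $\rho:H_1(L)\to\Lambda_0^\times$, put $W(\rho)=\sum N_\beta\,q^{\omega(\beta)}\rho(\partial\beta)$.

**Theorem D.** *Let $J$ be generic and let $\rho$ be a critical point of $W$.*

1. *The coefficients of $W(\rho)$ are algebraic numbers.*
2. *Suppose that $\omega$ is integer-valued on $H_2(X,L)$, that $\rho$ takes values in $\mathbb C[[q]]$, and that the Hessian determinant at $\rho$ is a nonzero series. Then $W(\rho)=\sum w_kq^k$ has coefficients in a number field $K$. For all but finitely many primes $p$, and all $k$,*
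$$w_k-p^{-2}\,\mathrm{Fr}_p(w_{k/p})\in\mathcal O_K\otimes\mathbb Z_p .$$
*Here $\mathrm{Fr}_p$ is the Frobenius automorphism, and $w_{k/p}=0$ if $p\nmid k$.*

Corollary 8.1 extends Theorem A to the potential corrected by spheres through a bounding four-chain, as in [ST, HH].

### Method and scope

We borrow from Ionel and Parker the idea of isolating a cluster of curves around an embedded one and inducting on multiplicity. For discs the clusters do not contribute additively, because their boundaries link. Their interaction is an even twist, and even twists preserve integrality.

The first possible failure of integrality is therefore a defect in $\mathbb R/\mathbb Z$ attached to a single embedded disc. We show that this defect is universal up to sign. Pushing a sphere through a Lagrangian then shows that it vanishes. No multiple cover of a disc is ever computed.

We use Fukaya's virtual chains [F1, F2], through the four properties listed in §3.1. We do not compare them with the global Kuranishi charts of [HH], and we do not treat higher genus.

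## 2. Twisting

Let $\Gamma$ be an abelian group with a homomorphism $\omega:\Gamma\to\mathbb R$, and fix $E>0$. A *potential* is a finite sum $W=\sum N_\beta x^\beta$ over classes with $\omega(\beta)>0$. Terms with $\omega(\beta)>E$ are always discarded. We call $W$ *integral* if its BPS numbers (1) are integers.

For a symmetric bilinear form $B:\Gamma\times\Gamma\to\mathbb R$, define
$$T_BW=\sum_{m\ge1}\frac1{m!}\sum_{\beta_1,\dots,\beta_m}\ \prod_{i}N_{\beta_i}x^{\beta_i}\sum_{\text{trees on }\{1,\dots,m\}}\ \prod_{\text{edges }ij}B(\beta_i,\beta_j).$$
Colouring the edges with two colours gives $T_{B+B'}=T_{B'}T_B$. Twists and BPS numbers are both compatible with pushing forward along homomorphisms of $\Gamma$.

Let $v$ be the unique formal solution of $v=\sum N_\beta x^\beta e^{B(\beta,v)}\beta$. Then
$$T_BW=\sum N_\beta x^\beta e^{B(\beta,v)}-\tfrac12B(v,v),\tag{2}$$
because the two terms count trees with a marked vertex and with a marked edge.

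For a subring $R\subset\mathbb Q$, call $B$ *$R$-even* if it is $R$-valued and $B(\beta,\beta)\in2R$ for all $\beta$. *Even* means $\mathbb Z$-even. The next lemma is a form of the "integrality of framing" of [KS, §6] and [SVW]. We include a proof.

**Lemma 2.1.** *If $a_i\in\mathbb Z$ and $B$ is an $R$-even form on $\mathbb Z^m$, then the BPS numbers of $T_B(\sum a_i\mathrm{Li}_2(x_i))$ lie in $R$.*

*Proof.* The BPS numbers are rational polynomials in the $B_{ij}$. By $p$-adic approximation at each prime not invertible in $R$, we may assume $R=\mathbb Z$.

Let $\lambda:\mathbb Z^m\to\mathbb Z$ be linear and nonnegative on the basis. We claim that $T_{\pm\lambda\otimes\lambda}$, followed by $x^\beta\mapsto(-1)^{\lambda(\beta)}x^\beta$, preserves integrality. This suffices. Indeed, if $\lambda_i$ are the coordinates, an even form is an integer combination of the forms $2\lambda_i^2$ and $(\lambda_i+\lambda_j)^2-\lambda_i^2-\lambda_j^2$, and for these the signs cancel. Since $T_{-B}W=-T_B(-W)$, we need only treat the plus sign.

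Fix a prime $p$ and let $\phi(x_i)=x_i^p$. By induction on degree, the BPS numbers of $W$ are $p$-integral exactly when $H=W-p^{-2}\phi W$ has $p$-integral coefficients.

Let $W$ be integral and put $\partial x^\beta=\lambda(\beta)x^\beta$. Then $\partial^2W$ and
$$G=e^{\partial W}=\prod(1-x^\gamma)^{-n_\gamma\lambda(\gamma)}$$
have integer coefficients. Let $k=\lambda(\beta)$. If $k=0$, twisting does not change the coefficient of $x^\beta$. If $k>0$, Cayley's weighted tree formula shows that the new coefficient is $k^{-2}[x^\beta]G^k$.

This settles the case $p\nmid k$. For $p\mid k$, put $F=\phi(G^{k/p})$. We must show
$$k^{-2}[x^\beta]\big(G^k-(-1)^{k-k/p}F\big)\in\mathbb Z_{(p)}.\tag{3}$$
With $h=\partial H$ we have $G^k=Fe^{kh}$ and $\partial F=kF\phi(\partial^2W)$. Hence
$$k^{-2}[x^\beta](G^k-F)=\sum_{j\ge1}\frac{k^{j-2}}{j!}[x^\beta]Fh^j.\tag{4}$$
The term $j=1$ is $p$-integral, because $Fh=\partial(FH)-H\partial F$. For odd $p$ the other terms are $p$-integral as well, which proves (3).

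Let $p=2$ and $4\mid k$. Only $j=2$ remains, and modulo $\mathbb Z_{(2)}$ it equals $\frac12[x^{\beta/2}]G^{k/2}h$. The same integration by parts shows that $[x^{\beta/2}]G^{k/2}h$ is divisible by $k/2$. So (3) holds.

Finally let $p=2$ and $k\equiv2\pmod4$. Only the terms $j=2^e$ with $e\ge1$ remain, and each factor $k^{j-2}/j!$ has valuation $-1$. Modulo $2$,
$$\sum_{e\ge1}h^{2^e}\equiv\sum_{e\ge1}\phi^e(\partial^2H)=\phi(\partial^2W).$$
So (4) is congruent to $\frac1{2k}[x^\beta]\partial F=\frac12[x^\beta]F$. Adding $2k^{-2}[x^\beta]F$ gives (3). ∎

## 3. Local potentials

### 3.1 The input from Fukaya's construction

In §§3–7, except in §3.3, $X$ may be open. The Lagrangian $L$ is properly embedded, oriented, spin and of Maslov class zero. A *curve* is a nonconstant $J$-holomorphic sphere, or a nonconstant $J$-holomorphic disc with boundary on $L$. Almost complex structures are tame and carry the $C^\infty$ topology.

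A relatively compact open set $O\subset X$ is *isolating* for $(J,E)$ if every curve of area at most $E$ in $\overline O$ lies in $O$. It is *admissible* if, in addition, no sphere among these curves meets $L$. By Gromov compactness, both conditions are open in $J$. We write $U=O\cap L$.

Fukaya works with closed $X$. Closedness is used to make the moduli spaces compact and to integrate over $L$. For isolating $O$, the moduli spaces of stable maps into $O$ of area at most $E$ are compact, and their boundaries are fibre products of spaces of the same kind. Their Kuranishi neighbourhoods can be shrunk to consist of maps into a compact subset of $O$. The construction therefore applies to $O$ and outputs compactly supported forms on $U$. This is the same localization that [IP] uses for closed curves.

For admissible $O$ we obtain, after choosing perturbation data, operations $\mathfrak m_{k,\beta}$ on $\Omega^*(U)$ and numbers $\mathfrak m_{-1,\beta}$. Here $\beta\in H_2(O,U)$ and $0<\omega(\beta)\le E$. Put
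$$V_\beta(b)=\mathfrak m_{-1,\beta}+\sum_{k\ge0}\frac{\langle\mathfrak m_{k,\beta}(b,\dots,b),b\rangle}{k+1},\qquad V=\sum x^\beta V_\beta,$$
where $b$ is a one-form with coefficients in the nilpotent ideal generated by the $x^\beta$.

The derivative of $V$ at $b$ is $a\mapsto\int a\wedge j(b)$, for a compactly supported two-form $j(b)$. Fukaya's superpotential and Maurer–Cartan equation are
$$\Psi(b)=V(b)-\tfrac12\int b\wedge db,\qquad db=j(b).$$
Other sign conventions replace $b$ by $-b$ or reverse all linking numbers, and neither change affects the argument. We use the following properties.

**(F1) Divisor property.** For closed $a$, we have $V_\beta(b+a)=e^{\langle a,\partial\beta\rangle}V_\beta(b)$. This is the compatibility with forgetful maps in [F1] and [F2, §4]. It implies that $j(b)$ is closed, with class $\sum x^\beta V_\beta(b)\,\partial\beta$ in $H^2_c(U;\mathbb R)=H_1(U;\mathbb R)$.

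**(F2) Normalization.** If $\beta$ contains no stable disc, then $V_\beta=0$. If all its stable discs are smooth, simple and regular, then $V_\beta(0)$ is their count with the orientation signs $\epsilon(C)=\pm1$.

**(F3) Locality.** The construction depends only on $(O,U,J)$ with its orientation and spin structure; $\omega$ only supplies the cutoff on classes. Suppose every stable disc of area at most $E$ in $O$ lies in one of the disjoint admissible sets $O_i\subset O$. Then perturbation data for the $O_i$ form perturbation data for $O$, and $V$ is the sum of their functionals. Indeed, the moduli spaces are disjoint unions, and fibre products between different $O_i$ are empty.

**(F4) Pseudo-isotopy.** Let $O$ be isolating along a path $J_t$, and admissible at $t=0,1$. Choose any perturbation data at the ends. There is a smooth path of functionals $V^t$, with closed compactly supported gradients $j^t$, such that
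$$\partial_tV^t(b)=\int c^t(b)\wedge\big(j^t(b)-db\big)$$
for some compactly supported one-forms $c^t(b)$, and
$$V^0=V^{J_0},\qquad V^1=V^{J_1}-\sum_{\alpha\in H_2(O)}s_\alpha x^\alpha .$$
Here $s_\alpha$ is the intersection number of $L$ with the virtual three-chain swept out by one-pointed $J_t$-spheres of class $\alpha$ in $O$. This is the pseudo-isotopy equation of [F2, §§3–4], with the sphere term from the wall-crossing theorem of [F2].

### 3.2 Propagators

A *propagator* on $U$ is a linear map $P$ from closed compactly supported two-forms to one-forms, such that $dPj=j$ and the pairing
$$\ell(j,j')=\int Pj\wedge j'$$
is symmetric. Propagators restrict to open subsets and can be added over disjoint unions.

Evaluating $\ell$ on Thom forms defines linking numbers $\ell(\gamma,\gamma')$ of disjoint links. For two propagators, $\ell'-\ell$ vanishes when either argument is compactly exact. So it is a symmetric form $B$ on $H_1(U)$, which we pull back to $H_2(O,U)$.

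The equation $j_*=j(Pj_*)$ has a unique solution, by iteration. Define
$$W(O,J,P)=V(Pj_*)-\tfrac12\ell(j_*,j_*).$$
This expression is stationary with respect to variations of $j_*$. We write $n_\beta(O,P)$ for its BPS numbers.

**Proposition 3.1.**

1. *$W(O,J,P)$ is independent of the perturbation data. Along a path as in (F4), it changes by $\sum s_\alpha x^\alpha$.*
2. *If $\ell'-\ell=B$, then $W(O,J,P')=T_BW(O,J,P)$.*
3. *In the situation of (F3), let $P_i$ be propagators for the $O_i$. Then $W(O,J,P)$ is the pushforward of $T_B\big(\sum_iW(O_i,J,P_i)\big)$, where $B$ is the difference between $P$ and $\bigoplus P_i$.*

*Proof.* (1) Define $W^t$ from $V^t$, and put $b_t=Pj_*^t$. By stationarity, $\partial_tW^t=(\partial_tV^t)(b_t)$. This vanishes by (F4), since $db_t=j^t(b_t)$.

(2) Write $W(O,J,P)=\sum N_\beta x^\beta$. Differentiating in $x$, and using stationarity and (F1), gives
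$$[j_*]=\sum N_\beta x^\beta\,\partial\beta.\tag{5}$$
Take $v$ as in (2), and let $\sigma$ be the substitution $x^\beta\mapsto x^\beta e^{B(\beta,v)}$. By (5), $[\sigma j_*]=\partial v$. Hence $(P'-P)\sigma j_*$ is closed, with period $B(\beta,v)$ on $\partial\beta$. By (F1), $\sigma j_*$ solves the equation for $P'$. The resulting value is $\sigma W-\frac12B(v,v)=T_BW$.

(3) Potentials add for $\bigoplus P_i$. Now apply (F3) and part (2). ∎

A framing of a knot in a spin three-manifold induces a spin structure on the knot. Call the framing *even* if this spin structure is the bounding one. Adding one twist changes the parity. We write $\gamma^+$ for the framed push-off of $\gamma$.

**Lemma 3.2.** *If every component of a null-homologous link $\Lambda$ is evenly framed, then $\mathrm{lk}(\Lambda,\Lambda^+)$ is even.*

*Proof.* The framing given by a Seifert surface has total self-linking zero. It is odd on an even number of components, because the link then bounds a spin surface. So it differs from the given framing by an even total number of twists. ∎

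Call a propagator *$R$-even* if its linking numbers lie in $R$, and $\ell(\gamma,\gamma^+)\in2R$ for every evenly framed knot $\gamma$. Two $R$-even propagators differ by an $R$-even form, since every homology class is represented by an evenly framed link.

By Lemma 3.2, the Biot–Savart propagator on $\mathbb R^3$ is even. A ball, or a solid torus with either spin structure, has a spin embedding in $\mathbb R^3$. So each carries an even propagator.

### 3.3 The potential of a closed Lagrangian

Let $(X,L)$ be closed. An *even framed basis* consists of disjoint evenly framed knots $c_1,\dots,c_r$ that represent a basis of $H_1(L)/\mathrm{Tors}$ and miss all holomorphic discs. For generic $J$ the disc boundaries form countably many circles (§4), so such knots exist.

Given $E$, choose tubes around the $c_i$ that miss the curves of area at most $E$. Let $\Theta_i$ be Thom forms in these tubes, pulled back from the normal disc using the framings. For a closed two-form $j$, let $\hat j=j-\sum k_i\Theta_i$ be the unique such combination that is exact. Choose linearly a primitive $P_cj$ of $\hat j$ with $\int P_cj\wedge\Theta_i=0$ for all $i$.

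Outside the tubes, $P_c$ is a propagator. Its linking numbers are
$$\ell_c(\gamma,\gamma')=\mathrm{lk}(\hat\gamma,\hat\gamma'),$$
where $\hat\gamma$ is the rationally null-homologous link obtained from $\gamma$ by subtracting parallel copies of the $c_i$. Since $\tau\hat\gamma$ bounds, these numbers lie in $\frac1\tau\mathbb Z$. Lemma 3.2, applied to $\tau$ parallel copies of $\hat\gamma$, shows that $P_c$ is $\mathbb Z[1/\tau]$-even.

Let $O$ be a neighbourhood of all curves of area at most $E$ that misses the tubes. We define $W$, up to area $E$, as the pushforward of $W(O,J,P_c)$ to $H_2(X,L)$. By Proposition 3.1 it does not depend on $O$ or on the tubes, and the definitions for different $E$ agree.

This is Fukaya's $\Psi$ reduced to cohomology. Indeed, by (F1) a closed part of $b$ can be absorbed into the local system, so we may assume $\int b\wedge\Theta_i=0$. A solution of $db=j(b)$ then equals $P_cj_*$ up to an exact form. Conversely, $P_cj_*$ solves this equation on all of $L$ exactly when $[j_*]=0$. By (5), this is the condition for a critical point of $W$, and in that case $\Psi=W$.

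Our main task is to prove the following local statement.

**Theorem 3.3.** *If $J$ is generic, $O$ is admissible and $P$ is even, then $W(O,J,P)$ is integral.*

## 4. Generic almost complex structures

Call $J$ *generic* if:

- all simple curves are regular, embedded and pairwise disjoint;
- simple spheres miss $L$, and simple discs meet $L$ only along their boundaries.

Simple curves have index zero, so standard transversality shows that generic $J$ form a residual set; see [MS, Ch. 3] and [OZ, La, ES1]. For such $J$ there are countably many simple curves. We identify them with their images.

Lazzarini's theorem [La] says that the image of any disc is a finite union of images of simple discs, and that its class is a positive integer combination of their classes. For generic $J$, it follows that every connected nonconstant stable map of genus zero has as its image a single simple curve $C$. Its class is a positive multiple of $[C]$.

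For compact $K\subset X$, let $Z(K)$ be the union of the simple curves in $K$ of area at most $E$. A *piece* is an open and closed subset of $Z(K)$.

**Lemma 4.1.** *Let $J$ be generic. Then $Z(K)$ is compact, and every neighbourhood of a simple curve $C\subset Z(K)$ contains a piece containing $C$. If $O$ is isolating and $\overline O\subset K$, then $Z(\overline O)$ is a piece.*

*Proof.* A Gromov limit of simple curves has a single simple curve as its image. So $Z(K)$ is compact, and the curve $C_z$ through $z\in Z(K)$ depends continuously on $z$ in the Hausdorff metric.

The continuous function $z\mapsto\max_{y\in C_z}\mathrm{dist}(y,C)$ takes countably many values. Its sublevel sets at omitted values are the required pieces. Finally, the condition $C_z\subset O$ is open, the condition $C_z\subset\overline O$ is closed, and the two are equivalent. ∎

A *thin neighbourhood* of a piece is an open neighbourhood whose closure lies in $K$ and misses the rest of $Z(K)$. Thin neighbourhoods are admissible.

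We also need a normal form near a disc. Let $Y=\mathbb C^3$, with coordinates $(z,w)=(z,w_1,w_2)$, and put
$$L_Y=\{(z,\zeta,\bar z\bar\zeta):|z|=1,\ \zeta\in\mathbb C\},\qquad C_0=\{|z|\le1,\ w=0\}.$$
Fix an orientation and a spin structure on $L_Y$.

**Lemma 4.2.** *Let $C\subset X$ be an embedded $J$-disc with $C\cap L=\partial C$. There is a diffeomorphism of germs $(X,L,C)\cong(Y,L_Y,C_0)$ that preserves the orientation and spin structure of the Lagrangian, and under which $J=i$ at every point of $C_0$.*

*Proof.* Choose a complement $F$ of $T\partial C$ in $TL|_{\partial C}$. Extend $F\otimes\mathbb C$ to a complex complement $N$ of $TC$. The bundle pair $(N,F)$ has Maslov index $-2$, so it is isomorphic to the normal pair of $C_0$.

Extend $C$ to a slightly larger smooth disc that meets $L$ cleanly along $\partial C$. The tubular neighbourhood theorem then gives a diffeomorphism of pairs that is complex linear along $C$.

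The swap $w_1\leftrightarrow w_2$ reverses the orientation of $L_Y$. The loop $\mathrm{diag}(z,\bar z)$ in $SU(2)$ extends over the disc. It gives an automorphism of the normal pair that twists $F$ once, and so exchanges the two spin structures. Composing with these two automorphisms, we can match both structures. ∎

In particular, $C$ has arbitrarily small *tubular neighbourhoods*. These meet $L$ in a solid torus, and their relative second homology is $\mathbb Z[C]$.

## 5. The defect of a disc

Let $J$ be generic and $O$ admissible. The *length* $\mathrm{len}(\beta)$ of $\beta\in H_2(O,U)$ is the largest number of terms in an expression $\beta=[C_1]+\dots+[C_k]$ by simple discs in $O$, with repetitions allowed. If there is no such expression, the length is zero and $n_\beta=0$.

We prove Theorem 3.3 by induction on length, for all $(X,L,J,O,P)$ at once. In length one, (F2) gives $n_\beta=\sum_{[C]=\beta}\epsilon(C)$. **In §§5–7, fix $d\ge2$ and assume that $n_\beta\in\mathbb Z$ whenever $\mathrm{len}(\beta)<d$.** All propagators in these sections are even.

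**Lemma 5.1.** *Partition $Z(\overline O)$ into finitely many pieces, with disjoint thin neighbourhoods $O_i\subset O$ and propagators $P_i$. If $\mathrm{len}(\beta)\le d$, then*
$$n_\beta(O,P)\equiv\sum_i\sum_{\gamma\mapsto\beta}n_\gamma(O_i,P_i)\pmod{\mathbb Z}.$$

*Proof.* Write $\sum_iW(O_i,J,P_i)=\sum_sa_s\mathrm{Li}_2(x^{\gamma_s})$, with nonzero real $a_s$. By Proposition 3.1(3), $W(O,J,P)$ is a specialization of
$$T_B\Big(\sum a_s\mathrm{Li}_2(x_s)\Big)=\sum_{\mathbf k}n'_{\mathbf k}\,\mathrm{Li}_2(x^{\mathbf k}),$$
where $B$ is even. The terms with $\sum k_s=1$ give the right side of the lemma.

Suppose that $\sum k_s\ge2$ and that $\sum k_s\gamma_s$ maps to $\beta$. Then $\sum k_s\,\mathrm{len}(\gamma_s)\le d$. So each $\gamma_s$ with $k_s>0$ has length less than $d$, and its $a_s$ is an integer. The number $n'_{\mathbf k}$ involves only these $a_s$, so it is an integer by Lemma 2.1. ∎

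Let $C$ be a simple disc, with $J$ generic near $C$, and put $E=d\,\omega(C)$. A *small neighbourhood* of $C$ is an admissible set $O\supset C$, contained in a tubular neighbourhood, in which $C$ is the only disc of area $\omega(C)$. Arbitrarily small ones exist, by regularity of $C$, Gromov compactness and Lemma 4.1.

Every other simple disc in a small neighbourhood has area at least $2\omega(C)$. So among classes of area at most $E$, only $d[C]$ has length $d$, and all the others are shorter. Define the *defect* of $C$ by
$$\nu(C)=n_{d[C]}(O,P)\in\mathbb R/\mathbb Z .$$

**Lemma 5.2.**

1. *$\nu(C)$ does not depend on $O$ or $P$.*
2. *If $J'$ is generic and sufficiently close to $J$, the nearby $J'$-disc has the same defect.*
3. *For any admissible $O$ and any $\beta$ with $\mathrm{len}(\beta)\le d$,*
$$n_\beta(O,P)\equiv\sum_{C\subset O,\ d[C]=\beta}\nu(C),$$
*and this sum is finite.*

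*Proof.* (1) It suffices to compare small neighbourhoods with $\overline{O'}\subset O$. Split $Z(\overline O)$ into $Z(\overline{O'})$ and its complement, with thin neighbourhoods $O_1\subset O'$ and $O_2$. By Lemma 5.1 and the induction hypothesis, both values equal $n_{d[C]}(O_1,P_1)$ modulo $\mathbb Z$.

(2) A small neighbourhood stays small under a small change of $J$. Its potential is unchanged, by Proposition 3.1(1).

(3) Take $E=\omega(\beta)$. Consider the discs that occur in expressions of $\beta$ with $d$ terms. Their classes have length one, so they cannot break or converge to multiple covers. Being regular, they are finite in number; call them $C_1,\dots,C_m$.

Partition $Z(\overline O)$ so that the $C_i$ lie in different pieces. Choose the thin neighbourhood $O_i\supset C_i$ to be small whenever $d[C_i]=\beta$. In Lemma 5.1, a class $\gamma\mapsto\beta$ then has length $d$ only if it is $d[C_i]$ in $O_i$. All other terms are integers. ∎

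It is convenient to record the sign together with the defect. Put
$$\delta(C)=(\epsilon(C),\nu(C))\in\mathbb Z\oplus\mathbb R/\mathbb Z .$$

## 6. The defect is universal

The diffeomorphism $\Phi(z,w)=(z\sqrt{1+|w_1|^2},\,w)$ carries $L_Y$ to the Harvey–Lawson Lagrangian
$$\{|z_1|^2-1=|z_2|^2=|z_3|^2,\ z_1z_2z_3\in\mathbb R_{\ge0}\}\subset\mathbb C^3 .$$
Give $Y$ the form $\Phi^*\omega_{\rm std}$. It tames $i$ near $C_0$, since $d\Phi$ is the identity along $C_0$. By Lemma 4.2 and (F3), every defect can be computed in $Y$.

We have $H_2(Y,L_Y)=\mathbb Z[C_0]$, and we call this integer the *degree*. There are no holomorphic spheres. Discs of degree one have minimal area, so they are simple and cannot break.

Suppose $J=\Phi^*i$ outside a compact set. Then the preimage under $\Phi$ of a large ball is admissible for $E=d\,\omega(C_0)$. Indeed, the Harvey–Lawson Lagrangian is asymptotic to a cone with smooth link. By monotonicity, a curve through a point at large distance $r$ has area at least a constant times $r^2$.

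In this section, a *good disc* is an embedded degree-one disc $C\subset Y$ with $C\cap L_Y=\partial C$. The next lemma assumes neither that $J_0$ is generic nor that $C$ is regular.

**Lemma 6.1 (conservation).** *Let $C$ be a good $J_0$-disc. Let $K$ be a compact neighbourhood of $C$, near which $J_0$ is defined, and in which $C$ is the only degree-one disc. Then the sum of $\delta(C')$ over the degree-one $J$-discs $C'\subset K$ is the same for all generic $J$ sufficiently close to $J_0$ near $K$.*

*Proof.* Extend $J_0|_K$ to $Y$ so that it equals $\Phi^*i$ at infinity. Any other degree-one disc that meets $C$ must leave $K$. It therefore has injective points in a collar outside $K$.

Perturbing $J_0$ in that collar makes these discs, and their evaluation maps, transverse [MS, §§3.2, 3.4]. Incidences with $C$ have expected dimension at most $2+2-6$ in the interior and $1+1-3$ on the boundary. So we may assume that no other degree-one disc meets $C$.

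Fix a large admissible ball $O\supset K$. The other degree-one discs in $O$ form a compact family, so they miss a compact neighbourhood $K_1\subset\mathrm{int}\,K$ of $C$. Choose a smaller compact neighbourhood $K_0\subset\mathrm{int}\,K_1$.

By Gromov compactness, $J_0$ has a connected open neighbourhood $\mathcal N$ with two properties. First, $O$ is admissible throughout $\mathcal N$. Second, every degree-one disc in $O$ either lies in $\mathrm{int}\,K_0$, or misses $K_1$ and is not contained in $K$.

By Proposition 3.1(1), the pair $\Delta=(n_{[C_0]},\,n_{d[C_0]}\bmod\mathbb Z)$ is constant on $\mathcal N$. At generic points of $\mathcal N$, it is the sum of $\delta$ over all degree-one discs in $O$, by Lemma 5.2(3).

Fix a generic $J^*$ very close to $J_0$. Given $J$ as in the statement, use a fixed cutoff function to form $J^\#\in\mathcal N$ equal to $J$ on $K_0$ and to $J^*$ outside $K_1$. Its degree-one discs are the $J$-discs in $K$ and the $J^*$-discs in $O\setminus K_1$. They are regular and finite in number, and $J^\#$ is generic near each of them.

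Perturb $J^\#$ to a generic structure and apply Lemma 5.2(2). This gives
$$\sum_{J\text{-discs in }K}\delta\;=\;\Delta-\sum_{J^*\text{-discs in }O\setminus K_1}\delta .$$
The right side does not depend on $J$. ∎

Suppose $C$ is a regular good disc for an arbitrary $J_0$. Then every nearby generic $J$ has exactly one nearby disc. By Lemma 6.1, its value of $\delta$ does not depend on $J$; call it $\delta(J_0,C)$. This extends the earlier definition, and it is constant along continuous paths of regular pairs $(J_0,C)$.

**Proposition 6.2.** *There is $\theta\in\mathbb R/\mathbb Z$, depending only on $d$, such that $\nu(C)=\epsilon(C)\,\theta$ for every simple disc $C$ and every generic $J$.*

*Proof.* By Lemma 4.2 we may take $C=C_0$, with $J=i$ along $C_0$. We show that $\epsilon\nu$ has the same value at $(J,C_0)$ as at $(i,C_0)$.

*Step 1: reduction to a linear equation.* The normal Cauchy–Riemann operator of $C_0$ has the form $D_A=\partial_{\bar z}-A(z)$, where $A(z)\in\mathrm{End}_{\mathbb R}(\mathbb C^2)$. Its boundary condition is $zw_2=\bar w_1$, and it has index zero. The disc is regular exactly when $D_A$ is invertible. Comparing Fourier coefficients shows that $D_0$ is invertible.

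For a smooth $\mathbb C^2$-valued function $f(z,w)$, define
$$J_f(\dot z,\dot w)=\big(i\dot z,\ i\dot w-2i\,\overline{\dot z}\,f(z,w)\big).$$
This almost complex structure is tame near $C_0$ when $f$ is small there. Projection to $z$ is holomorphic. So the degree-one discs are the graphs of the solutions of $\partial_{\bar z}w=f(z,w)$ with the boundary condition above.

For $f=A(z)w$, the structure $J_f$ equals $i$ along $C_0$ and has normal operator $D_A$. Join $J$ to $J_f$ by a straight line in a chart on the space of linear complex structures. The normal operator is constant along this path, so $\delta$ is constant too.

*Step 2: a generic path of operators.* Choose a path $A_t$ from $A$ to $0$. The equation $D_{A_t}\xi=0$, with $\|\xi\|_{L^2}=1$, is transverse when the path is allowed to vary. Indeed, a cokernel element orthogonal to every $\dot A\xi$ vanishes on an open set, and hence everywhere by unique continuation.

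For a generic path, the solutions $(t,\xi)$ therefore form a compact zero-manifold. So $D_{A_t}$ fails to be invertible at only finitely many times, and at each of them its kernel is one-dimensional. It remains to show that $\epsilon\nu$ does not change across such a time $t_0$.

*Step 3: crossing a wall.* Let $\xi$ span the kernel at $t_0$, and let $\eta$ span the $L^2$-orthogonal complement of the image. Extend $\eta$ smoothly beyond the disc, and consider
$$f_{t,s}(z,w)=A_t(z)w+(|w|^2-s)\,\eta(z).$$
Lyapunov–Schmidt reduction identifies the small solutions $w=r\xi+\cdots$ with the zeros of a smooth real function $\kappa(t,s,r)$. We have $\kappa(t,0,0)=0$, and a solution is regular exactly when $\kappa_r\ne0$. At $(t_0,0,0)$, up to a common nonzero factor,
$$\kappa_r=0,\qquad\kappa_{rr}=2\int|\xi|^2|\eta|^2\neq0,\qquad\kappa_s=-\int|\eta|^2\ne0 .$$

So the zero set is a graph $s=S(t,r)$, with $S_r=0$ and $S_{rr}\neq0$ at $(t_0,0)$. Near this point, the regular solutions form two connected sets, $S_r>0$ and $S_r<0$. On them $\delta$ takes constant values $\delta_+$ and $\delta_-$.

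At $(t,s)=(t_0,0)$, the disc $C_0$ is isolated. Keep $t=t_0$ and take $s$ small. For one sign of $s$ there is no nearby disc. For the other there are two, one in each of the two sets. Lemma 6.1 gives $\delta_++\delta_-=0$.

Hence $\epsilon\nu$ takes the same value on both sets. These sets contain the solutions with $r=s=0$ and $t\ne t_0$, whose normal operators are $D_{A_t}$. By Step 1, $\epsilon\nu$ is the same on both sides of $t_0$. ∎

## 7. The defect vanishes

Let $S$ be the zero section of $\pi:\mathcal O(-1)^{\oplus2}\to\mathbb P^1$. Use the chart $(z,w_1,w_2)$ in which $w_1,w_2,zw_1,zw_2$ extend to global holomorphic functions. Put $w'=w_2-izw_1$ and
$$L'=\{w_1=\bar z,\ \mathrm{Im}\,w'=0\}.$$
This submanifold meets $S$ only at the origin.

*There is no nonconstant holomorphic disc on $L'$.* The functions $zw_1$ and $w'$ are real on $L'$, so they are constant on any disc. Thus $zw_1=r^2$ and $w_2=c$ are constant, with $\mathrm{Im}\,c=r^2$, and $|z|=r$ on the boundary.

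If $r=0$, the boundary is a point. If $r>0$, then $c\ne0$, so $z=(zw_2)/c$ is a holomorphic function on the disc. It has no zeros and has constant modulus on the boundary, so it is constant. In both cases the disc is constant.

Next we choose a symplectic form. Let $\sigma$ be an area form on $\mathbb P^1$ that is Euclidean near $z=0$. Let $\chi(z)\ge0$ vanish near $0$ and equal $1$ near $\infty$. Then
$$h=|w_1|^2+|w'|^2+\chi(z)\big(|zw_1|^2+|zw_2|^2\big)$$
is a Hermitian metric on the bundle. For small $\varepsilon$, the form $\omega=\pi^*\sigma+\frac i2\partial\bar\partial h$ is Kähler on $X=\{h<\varepsilon\}$. Near the origin it is Euclidean in the coordinates $(z,w_1,w')$. So $L=L'\cap X$ is a Lagrangian ball, and its Maslov class vanishes.

The set $O=\{h<\varepsilon/2\}$ is isolating, since the only curves are covers of $S$. We have $H_2(O,U)=\mathbb Z[S]$, and we take $E=d\,\omega(S)$.

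Let $\psi_t$ be a compactly supported flow that translates $\mathrm{Im}\,w'$ near the origin, and put $J_t=\psi_t^*i$. For $|t|\le t_1$ with $t_1$ small, $O$ stays isolating. The sphere $\psi_t^{-1}(S)$ meets $L$ only at $t=0$, where it crosses transversally at one point.

By the Aspinwall–Morrison formula [Vo], the degree $k$ covers of $S$ have virtual count $k^{-3}$. With one marked point they sweep out $k^{-2}[S]$. So $s_{k[S]}=\pm k^{-2}$, with a sign independent of $k$. Proposition 3.1(1) gives
$$W(O,J_{t_1},P)-W(O,J_{-t_1},P)=\pm\mathrm{Li}_2(x^{[S]}).$$
Thus $n_{[S]}$ changes by $\pm1$, while $n_{d[S]}$ does not change.

Now perturb both ends to generic structures. Lemma 5.2(3) and Proposition 6.2 give $n_{d[S]}\equiv n_{[S]}\,\theta$ at each end. Subtracting, we get $\theta=0$.

So every defect vanishes. By Lemma 5.2(3), $n_\beta\in\mathbb Z$ for every class of length $d$. This completes the induction and proves Theorem 3.3. ∎

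## 8. Proofs of Theorems A and B

Let $(X,L)$ be closed, let $J$ be generic, and fix $E$. By Lemma 4.1, we can partition $Z(X)$ into finitely many pieces, each of which either misses $L$ or lies in a tubular neighbourhood of a disc. Choose disjoint thin neighbourhoods $O_i$ with the same property, missing the tubes around the knots $c_1,\dots,c_r$.

Each $O_i$ carries an even propagator $P_i$. By Theorem 3.3, $\sum_i W(O_i,J,P_i)$ is integral. By §3.3, the difference $B$ between $P_c$ and $\bigoplus P_i$ is $\frac1\tau\mathbb Z$-valued and $\mathbb Z[1/\tau]$-even. Proposition 3.1(3) now gives Theorem B. Lemma 2.1 then gives Theorem A for generic $J$.

If $b_1(L)=0$ and no $J$-sphere meets $L$, then $X$ itself is admissible. So $W$ is unchanged, up to area $E$, by a small generic perturbation of $J$. This proves the last assertion of Theorem A. ∎

Suppose now that $L=\partial G$ for a four-chain $G$ with coefficients in $\mathbb Z[1/\tau]$. As in [ST, HH], one cancels the wall-crossing term in (F4) by setting, with the appropriate sign,
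$$\overline W=W\pm\sum_\alpha\big(G\cdot\mathrm{ev}_*[\overline{\mathcal M}_{0,1}(\alpha)]^{\rm vir}\big)\,x^\alpha .$$
If $b_1(L)=0$, this series is independent of $J$.

**Corollary 8.1.** *The BPS numbers of $\overline W$ lie in $\mathbb Z[1/\tau]$.*

*Proof.* Fix $E$ and perturb $J$ slightly. By [IP, §§2, 8], the stable spheres of area at most $E$ split into finitely many clusters. Each cluster is as close as we like to an embedded sphere $C$, and it contributes $\sum_k e_k\mathrm{Li}_3(x^{k[C]})$ with $e_k\in\mathbb Z$.

Take the clusters inside tubular neighbourhoods that miss $L$. The contribution of a cluster to the correction term is then $\sum_k k\,e_k\,(G\cdot C)\,\mathrm{Li}_2(x^{k[C]})$. Its coefficients lie in $\mathbb Z[1/\tau]$. ∎

## 9. Proof of Theorem C

We construct an $\mathbb{RP}^3$ that bounds a single disc of very small area, with homologically nontrivial boundary.

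*The local geometry.* Let $M$ be the blow-up of $\mathbb P^3$ at $[1:0:0:0]$. Let $D\subset M$ be the proper transform of the quadric $z_0z_1+z_2z_3=0$. Then $D$ is an ample del Pezzo surface of degree $7$, with normal bundle $-K_D$, and $c_1(M)=2[D]$.

Choose toric Kähler forms $\omega_e$ on $M$, smooth in $e\in(0,1)$ and symmetric in $z_2,z_3$, with moment polytope
$$\{\mu_i\ge0,\ \ \mu_0+\mu_1+\mu_2+\mu_3=1,\ \ \mu_0\le1-e\}.$$
Let $L_e$ be the closure of the subset of the open orbit defined by
$$\mu_0=\mu_1,\qquad\mu_2=\mu_3,\qquad z_2z_3/z_0z_1>0 .$$
For $e<\frac12$ it misses the exceptional divisor. Action-angle coordinates identify it with the Lagrangian $\{[u:\bar u:v:\bar v]\}\cong\mathbb{RP}^3$ in $\mathbb P^3$. For $\frac14\le e\le\frac12$, all the $L_e$ lie in one compact subset of $M\setminus D$.

The affine variety $M\setminus D$ contains no holomorphic spheres. The function $f=z_0z_1/(z_0z_1+z_2z_3)$ is holomorphic on it and maps $L_e$ to $[0,1]$. So $f$ is constant on any disc in $M\setminus D$ with boundary on $L_e$. There are three cases.

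- **$0<f<1$.** The disc lies in the open orbit. The intersection of $L_e$ with this orbit is a torus times an interval, and it is $\pi_1$-injective. So the disc has area zero.
- **$f=0$.** The function $z_2/z_3$ is holomorphic and nowhere zero on the disc, with modulus one on the boundary. It is therefore constant, and the boundary is a point.
- **$f=1$.** The disc lies in the chart $\mathbb C^3\subset M$ with coordinates $(a,b,c)=(z_1/z_0,\,z_2/z_1,\,z_3/z_1)$. Its boundary lies on a circle $\{|a|=r,\ b=c=0\}$. So a nonconstant disc covers $C=\{|a|\le r,\ b=c=0\}$.

The disc $C$ has area $\frac12-e$, and $\partial C$ generates $H_1(L_e)$. Near $\partial C$, the Lagrangian satisfies $|b|=|c|$ and $abc\ge0$. So the normal boundary condition of $C$ is that of $C_0$, and $C$ is regular.

Fix a compact set $K\subset M\setminus D$ whose interior contains the closure of the union of these $L_e$. By monotonicity there is $\hbar>0$, independent of $e$, such that a curve that meets $L_e$ and leaves $K$ has area at least $\hbar$ inside $K$. Fix $e\in[\frac14,\frac12)$ with $E:=1-2e<\hbar$.

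*Closing up.* Let $\pi:X_0\to D$ be a generic Calabi–Yau Weierstrass fibration. It is a smooth projective threefold containing $D$ as a section, with normal bundle $K_D$. For small $s>0$, the class
$$\pi^*[\omega_e|_D]+s\big([D]-\pi^*K_D\big)$$
is Kähler and restricts to $[\omega_e|_D]$. By Moser's theorem, the two copies of $D$ are symplectomorphic.

Form the symplectic sum $X=M\#_DX_0$ [Go], leaving $K$ untouched. For a two-cycle glued from $A\subset M$ and $A_0\subset X_0$, the first Chern number is
$$c_1(M)(A)+c_1(X_0)(A_0)-2A\cdot D=0 .$$
Since $H_1(L_e)$ is finite, $L=L_e$ has Maslov class zero in $X$.

*The count.* Take $J$ equal to the given complex structure on $K$, and then perturb it slightly to a generic one. All stable discs of area at most $E=2\omega(C)$ lie in a tubular neighbourhood of $C$, and exactly one has degree one.

Put $x=x^{[C]}$. By Theorem 3.3 and Proposition 3.1, up to area $E$,
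$$W=T_B\big(\pm\mathrm{Li}_2(x)+m\,\mathrm{Li}_2(x^2)\big),\qquad m\in\mathbb Z .$$
Here $B\equiv\mathrm{lk}(\partial C,\partial C^+)\equiv\frac12\pmod{\mathbb Z}$. The two-vertex tree contributes $\frac12Bx^2$. Therefore
$$n_{2[C]}=m+\tfrac B2\in\tfrac14+\tfrac12\mathbb Z.\qquad∎$$

## 10. Proof of Theorem D

Put $X_\beta=q^{\omega(\beta)}\rho(\partial\beta)$. The critical point equation is
$$\sum N_\beta X_\beta\,\partial\beta=\sum n_\beta\,\mathrm{Li}_1(X_\beta)\,\partial\beta=0\quad\text{in }H_1(L)\otimes\Lambda_0.\tag{6}$$

(1) Let $\mathcal D$ be a derivation of the field $\mathbb C$, acting on coefficients. By Theorem A it kills every $N_\beta$. Hence $\mathcal D(W(\rho))$ is the pairing of (6) with the homomorphism $\mathcal D\rho/\rho$, and so it vanishes. A complex number killed by every derivation is algebraic.

(2) Put $y_i=\rho(c_i)$. Applying $\mathcal D$ to (6) and using nondegeneracy gives $\mathcal Dy_i=0$. So the $y_i$ have algebraic coefficients.

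Let $k_i(\beta)$ be the coordinates of $\partial\beta$ in the basis $c_i$. Exponentiating (6) gives the equivalent system
$$\prod_\beta(1-X_\beta)^{-n_\beta k_i(\beta)}=1,\qquad i=1,\dots,r .$$
By Theorem A, this system has coefficients in $\mathbb Z[1/\tau,\,e^{2\pi i/\tau}]$. Its Jacobian determinant at $y$ is $cq^m+\cdots$, with $c\ne0$.

Choose a number field $K$ and a ring $A=\mathcal O_K[1/N]$ containing this coefficient ring, $c^{-1}$, the $y_i(0)^{-1}$, and the coefficients of the $y_i$ through order $2m$. Hensel's lemma gives a solution in $A[[q]]$ congruent to $y$ modulo $q^{m+1}$. Such a solution is unique over $\mathbb C[[q]]$. Therefore $\rho$ takes values in $A[[q]]^\times$.

Let $p\nmid N$ be odd and unramified in $K$, and put $\mathcal R=(\mathcal O_K\otimes\mathbb Z_p)[[q]]$. Let $\phi$ act by $\mathrm{Fr}_p$ on coefficients and by $q\mapsto q^p$. Since $\phi$ lifts the $p$-th power map, there is a homomorphism $u:H_1(L)\to\mathcal R$ with $\rho^p=\phi(\rho)\,e^{pu}$. Taylor expansion gives
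$$\sum_\beta n_\beta\,\mathrm{Li}_2(X_\beta^p)=\sum_{k\ge0}\frac{p^k}{k!}\sum_\beta n_\beta\,u(\partial\beta)^k\,\phi\big(\mathrm{Li}_{2-k}(X_\beta)\big).$$

The term $k=0$ is $\phi(W(\rho))$. The term $k=1$ vanishes by (6). The terms with $k\ge2$ lie in $p^2\mathcal R$, because $\mathrm{Li}_{2-k}$ has integer coefficients and $p^k/k!\in p^2\mathbb Z_p$.

Finally, $\mathrm{Li}_2(X_\beta)-p^{-2}\mathrm{Li}_2(X_\beta^p)\in\mathcal R$ for each $\beta$. Summing with the $p$-integral weights $n_\beta$ gives $W(\rho)-p^{-2}\phi(W(\rho))\in\mathcal R$. ∎
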